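\documentclass[conference]{IEEEtran}
\usepackage{times,amssymb,amsmath,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\providecommand\qed{\rule{1mm}{2mm}\medskip}
\newcommand\nd{\noindent}
\newcommand\cA{{\mathcal A}}
\newcommand\cC{{\mathcal C}}
\newcommand\cF{{\mathcal F}}
\newcommand\cG{{\mathcal G}}
\newcommand\cM{{\mathcal M}}
\newcommand\cP{{\mathcal P}}
\newcommand\cS{{\mathcal S}}
\newcommand\cX{{\mathcal X}}
\newcommand\cZ{{\mathcal Z}}
\newcommand\ff{{\mathbb F}}
\newcommand\one{{\mathbf 1}}
\DeclareMathOperator{\E}{\mathsf{E}}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{An Alphabet-Independent Bound on Group Codes with Multiple Recovering Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose that each symbol of a code can be computed from any one of $t$ disjoint sets of at most $r$ other symbols. Tamo and Barg showed that the rate of the code is then at most about $t^{-1/r}$. For $r\ge3$ we prove the bound $t^{-2/(r-1)+o(1)}$ for all group codes, with an error term that depends neither on the length nor on the alphabet. The result covers linear codes over every field and linear array codes of every sub-packetization. For $r=3$ the exponent is optimal.
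\end{abstract}

\section{Introduction}
In a locally recoverable (LRC) code a lost symbol is restored by reading a few other symbols. If this can be done in several disjoint ways, then several users can read the same data at once. This paper is concerned with the loss of rate caused by this property.

Let $\cC\subset\Gamma^n$ be a code of cardinality $q^k$ over an alphabet $\Gamma$ of size $q$, and write $\cC_R$ for its projection on $R\subset[n]$. A set $R\subset[n]\backslash v$ is a {\em recovering set} of the coordinate $v$ if any two codewords that agree on $R$ also agree at $v$.

\vspace*{.1in}
\nd{\sc Definition:} We call $\cC$ an $(n,k,r,t)$ LRC code if every coordinate has $t$ pairwise disjoint recovering sets of size at most $r$. We call $\cC$ a {\em group code} if $\Gamma$ is a finite group, not necessarily abelian, and $\cC$ is a subgroup of $\Gamma^n$.
\vspace*{.1in}

Linear codes over fields and rings are group codes. So are linear array codes, in which a symbol is a vector of any length (the sub-packetization). Our starting point is the following result.

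\begin{theorem}[\cite{TB,TBF}]\label{thm:TB}
The rate and the distance of an $(n,k,r,t)$ LRC code satisfy
\begin{equation}\label{eq:TB}
\frac kn\le\frac1{\prod_{j=1}^t(1+\frac1{jr})},\qquad
d\le n-\sum_{i=0}^t\Big\lfloor\frac{k-1}{r^i}\Big\rfloor .
\end{equation}
\end{theorem}

This bound on the rate is of order $t^{-1/r}$, while the binary codes of \cite{WZL} have rate $r/(r+t)$. Sharper bounds are known for linear codes with small $t$ or with a regular parity-check matrix \cite{PLK,BK,KC}.

Large values of $t$ have been studied mainly in the case $t=\Omega(n)$, which is that of locally correctable codes. Over an arbitrary alphabet one then has $k=O(\log n)$ for $r=2$ \cite{BGT}, and $k=\tilde O(n^{1-1/(r-1)})$ for $r\ge3$ by a refinement of the Katz--Trevisan bound \cite{KT,IS,DGGW}. Like \eqref{eq:TB}, the latter estimate can be proved by finding a small set of coordinates from which all the others are recovered one after another. Dvir, Gopi, Gu, and Wigderson \cite{DGGW} showed that no such argument can improve the exponent $1/(r-1)$, and raised the question whether codes over large alphabets attain it. Better exponents are known over small alphabets \cite{KdW,KM1,KM2,AG,Lin}. The closest to our result is the bound $k=\tilde O(n^{1-2/(r-1)})$ for binary linear codes and odd $r$, due to Kothari and Manohar \cite{KM1} for $r=3$ and to Alrabiah and Guruswami \cite{AG} for $r\ge5$.

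We obtain the exponent $2/(r-1)$ for all $r\ge3$, with no restriction on the size of the alphabet and no relation between $t$ and $n$.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Let $r\ge3$, $t\ge2$, and
$$
\varepsilon(r,t)=t^{-2/(r-1)}\exp\big(c\,r(\ln t)^{4/5}\big).
$$
The rate of every $(n,k,r,t)$ LRC group code satisfies
\begin{equation}\label{eq:rate}
\frac kn\le\varepsilon(r,t).
\end{equation}
Moreover, let $V_1,\dots,V_n$ be finite-dimensional subspaces of a vector space over any field, and put $V_R=\sum_{u\in R}V_u$. Suppose that for every $v$ there are $t$ pairwise disjoint sets $R\subset[n]\backslash v$ of size at most $r$ with $V_v\subset V_R$. Then
\begin{equation}\label{eq:dim}
\dim V_{[n]}\le\varepsilon(r,t)\sum_{u=1}^n\dim V_u .
\end{equation}
\end{theorem}

\nd{\sc Remarks:}\\
1. For fixed $r$ and $t\to\infty$, the exponent in \eqref{eq:rate} is more than twice that in \eqref{eq:TB}. For $t=\Omega(n)$ we get $k\le n^{1-2/(r-1)+o(1)}$. Thus the question of \cite{DGGW} has a negative answer for group codes, however large the alphabet.

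\vspace*{.05in}\nd 2. {\sc On tightness of the bound} \eqref{eq:rate}. The repetition code has rate $1/(t+1)$. Hence for $r=3$ the largest rate of a group code, taken over all lengths and alphabets, is $t^{-1+o(1)}$. For $r\ge4$ the true exponent lies between $2/(r-1)$ and $1$, and we do not determine it.

\vspace*{.05in}\nd 3. {\sc On the assumptions.} Theorem \ref{thm:TB} needs no group structure, and we do not know whether \eqref{eq:rate} holds without it over all alphabets. The bound on the distance is not addressed here.

\vspace*{.05in}\nd 4. {\sc On the proof.} We first recover each symbol from two sets of coordinates, neither of which says much about the position of the symbol once it is mixed with a sparse random set. Reducing to two queries goes back to \cite{KdW}. Long chains of recoveries, and the separate treatment of their frequent suffixes, come from \cite{KM1}, and the second moment computation follows \cite{MNSZ}. The main step is Lemma \ref{lemma:two}. It takes the place of the usual two-query bounds, which require a small alphabet \cite{KdW} or scalar symbols \cite{DS}. We prove it by counting dimensions in high tensor powers; products of two codewords were used for a different question on disjoint recovering sets in \cite{RV}.

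\section{An Upper Bound on the Dimension of Linear LRC Codes}
Throughout, $c_1,c_2,\dots$ are absolute constants, and mutual information is measured in nats. For subspaces $P,U$ we write
$$
[P:U]=\dim P-\dim(P\cap U).
$$
This quantity is increasing and subadditive in $P$ and decreasing in $U$. It does not increase when a linear map is applied to both spaces.

\subsection{The recovering tree}
Suppose that every $v\in[n]$ is assigned $t$ pairwise disjoint ordered sets of size exactly $r$, which we call its recovering sets. Fix an integer $h\ge1$ and put
\begin{equation}\label{eq:par}
\ell=2rh,\qquad K=t^{1/h},\qquad \rho=(K/t)^{2/(r-1)}.
\end{equation}
Since $r\ge3$, we have $1/t\le K/t\le\rho\le1$.

We grow a random tree whose vertices are labeled by coordinates. To {\em expand} a vertex means to choose one of the $t$ recovering sets of its label, uniformly and independently of the other choices, and to attach $r$ children labeled by the elements of this set. The root $a_0$ has label $v$. Step $i=1,\dots,h$ is as follows.
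\begin{itemize}
\item If $r=2s+1$, expand $a_{i-1}$. The first $s$ children are left leaves, the next $s$ are right leaves, and the last one is $a_i$.
\item If $r=2s+2$, expand $a_{i-1}$. The first $s$ children are left leaves, the next $s$ are right leaves, and the last two are $b_i$ and $a_i$. Then expand $b_i$ into $s+1$ left leaves and $s+1$ right leaves.
\end{itemize}
At the end, $a_h$ is declared a left leaf; it is not counted among the leaves of any step. The shape of the tree is fixed, and it has at most $\ell$ vertices besides the root. Let $A$ and $B$ be the sets of labels of the left and of the right leaves. For a given $v$, the pair $(A,B)$ takes at most $t^{2h}$ values.

\begin{lemma}\label{lemma:mask}
There is a random set $\Pi\subset[n]$, independent of the labeled tree, such that $\E|\Pi|\le8^\ell\rho n$ and, for every distribution of the label $v$ of the root,
$$
I(v;A\cup\Pi)\le\ell,\qquad I(v;B\cup\Pi)\le\ell .
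$$
\end{lemma}

\begin{IEEEproof}
An {\em atom} is a pair formed of a leaf and a coordinate. It {\em occurs} if the leaf is labeled by this coordinate. Let $F$ be a nonempty set of atoms, $y$ a vertex other than the root, and $u\in[n]$. Denote by $p_{y,u}(F)$ the probability that all the atoms of $F$ occur when the subtree rooted at $y$ is grown from the label $u$. If $F$ involves a leaf outside this subtree, put $p_{y,u}(F)=0$. Define
$$
w(F)=\min\Big\{1,\ \rho\,\one_{|F|=1}+\frac Kt\sum_{y,u}p_{y,u}(F)\Big\}.
$$
Since $\sum_Fp_{y,u}(F)\le2^\ell$, we have $\sum_Fw(F)\le\ell(1+2^\ell)\rho n$. Form a random family $\cP$ by including each $F$ independently with probability $w(F)$, and let $\Pi$ be the set of coordinates that appear in its members. Then $\E|\Pi|\le\ell^2(1+2^\ell)\rho n\le8^\ell\rho n$.

For a family $\cF$ put $w(\cF)=\prod_{F\in\cF}w(F)$. Let $w^*(F)$ be the maximum of $w(\cF)$ over the partitions $\cF$ of $F$, with $w^*(\emptyset)=1$. We claim that if the atoms of $F$ are all on the left or all on the right, then for every $v$
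\begin{equation}\label{eq:spread}
\Pr(F\text{ occurs})\le w^*(F).
\end{equation}

Let $F_i$ be the part of $F$ that belongs to step $i$. We first show that if $F_i\ne\emptyset$, then
\begin{equation}\label{eq:step}
\Pr(F_i\text{ occurs}\mid\text{steps }1,\dots,i-1)\le w^*(F_i)/K .
\end{equation}
By disjointness of the recovering sets, an expansion gives a specified label to a specified child with probability at most $1/t$. There are three cases.
\begin{itemize}
\item $F_i$ involves only children of $a_{i-1}$. Then $|F_i|\le s$, and the probability is at most $1/t\le\rho^s/K$. Use the partition into single atoms.
\item $F_i$ involves children of both $a_{i-1}$ and $b_i$. Then $|F_i|\le r-1$, and the probability is at most $1/t^2=\rho^{r-1}/K^2$. Use the same partition.
\item $F_i$ involves only children of $b_i$. The probability is at most $1/t\le1/K$, and also at most $\frac1t\sum_up_{b_i,u}(F_i)$. Hence it is at most $w(F_i)/K$.
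\end{itemize}

If $F$ does not involve $a_h$, then \eqref{eq:spread} follows by multiplying the inequalities \eqref{eq:step}. Suppose that it does. If all the $F_i$ are nonempty, the product contains the factor $K^{-h}=1/t\le\rho$, which accounts for the atom at $a_h$. Otherwise take $i$ with $F_i=\emptyset$, and let $F'$ be the part of $F$ in the subtree rooted at $a_i$. Given steps $1,\dots,i-1$, the set $F'$ occurs with probability at most $\min\{1,\frac1t\sum_up_{a_i,u}(F')\}\le w(F')$. Together with \eqref{eq:step} for the earlier steps, this proves \eqref{eq:spread}.

Now fix $v$. Let $\cA$ be a partition of the set of occurring left atoms that attains $w^*$, chosen by a fixed rule. By \eqref{eq:spread}, its parts have positive weight. Hence every subfamily of $\cA$ is an optimal partition of its own union, and \eqref{eq:spread} gives $\Pr(\cF\subset\cA)\le w(\cF)$ for every family $\cF$. The law of $\cP\cup\cA$ has density
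$$
f(\cX)=\E\big(\one_{\cA\subset\cX}/w(\cA)\big)
$$
with respect to the law of $\cP$. If $\cA'$ is an independent copy of $\cA$, then
$$
\E f(\cP)^2=\E\frac1{w(\cA\cap\cA')}
\le\E\sum_{\cF\subset\cA'}\frac{\Pr(\cF\subset\cA)}{w(\cF)}\le2^\ell .
$$
By Jensen's inequality, the divergence of the law of $\cP\cup\cA$ from that of $\cP$ is at most $\ell\ln2$. The latter law does not depend on $v$, so $I(v;\cP\cup\cA)\le\ell$ for any distribution of $v$. Finally, $A\cup\Pi$ is a function of $\cP\cup\cA$. The proof for $B$ is the same.
\end{IEEEproof}

\subsection{Proof of the bound on the dimension \eqref{eq:dim}}
We use the following lemma, which is proved in Sect.~\ref{sec:two}.

\begin{lemma}\label{lemma:two}
Let $\lambda,\ell\ge1$ and $\Omega\ge2$ be integers. In a finite-dimensional space $V$, let $V_1,\dots,V_n$ be subspaces of dimension at most $4\lambda$, and let $W_1,\dots,W_\kappa$ be linearly independent subspaces of dimension $\lambda$. Suppose that for each $i\in[\kappa]$ we are given a random pair $(A,B)$ of subsets of $[n]$ that takes at most $\Omega$ values and always satisfies
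$$
|A|,|B|\le\ell,\qquad W_i\subset V_A+V_B .
$$
Let $\Pi$ be a random subset of $[n]$, independent of $(i,A,B)$, such that $I(i;A\cup\Pi)\le\ell$ and $I(i;B\cup\Pi)\le\ell$ for every distribution of $i$. Then
$$
\kappa\le(2+\E|\Pi|)\exp\big(c_1(\ell+(\ln\Omega)^{2/3})\big).
$$
\end{lemma}

Extension of scalars preserves dimensions, so we may assume that the field is infinite. Take $h=\lceil(\ln t)^{1/5}\rceil$ in \eqref{eq:par}.

Order the spaces $V_u$ greedily, each time choosing one of the largest dimension modulo the sum of those already chosen. Call this dimension its {\em increment}. The increments do not increase, and their sum is $\dim V_{[n]}$. For $L\in\{1,2,4,\dots\}$ let $\kappa_L$ be the number of increments in $[L,2L)$, and let $n_L$ be the number of coordinates with $\dim V_u\ge L/(2\ell)$. We show that
\begin{equation}\label{eq:scale}
\kappa_L\le\rho\,n_L\exp\big(c_2(\ell+(h\ln t)^{2/3})\big).
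\end{equation}

Assume that $\kappa_L>0$, and factor out the sum of the spaces whose increments are at least $2L$. In the quotient all the $V_u$ have dimension less than $2L$. The $\kappa_L$ spaces $V_{v_i}$ with increments in $[L,2L)$ contain independent subspaces $W_i$ of dimension $L$.

Keep only the $n_L$ coordinates counted above, which include all the $v_i$, and delete the others from the recovering sets. A shortened recovering set $R$ of $v$ satisfies
\begin{equation}\label{eq:approx}
[V_v:V_R]\le rL/(2\ell)=L/(4h).
\end{equation}
Next replace the whole system by a direct sum of many copies of it. This multiplies $\kappa_L$ and $n_L$ by the same number, so we may assume that $\rho n_L\ge1$ and $n_L>rt$. There is now room to enlarge the recovering sets of each coordinate to size exactly $r$ while keeping them disjoint, and \eqref{eq:approx} remains true.

Grow the recovering tree from $v_i$. It uses at most $2h$ expansions, so $[W_i:V_A+V_B]\le\lfloor L/2\rfloor$ by \eqref{eq:approx}. Since the field is infinite, there is a subspace $W_i'\subset W_i$ of dimension $\lfloor L/2\rfloor$ such that
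$$
W_i'+\big(W_i\cap(V_A+V_B)\big)=W_i
$$
for each of the finitely many values of $(A,B)$. Factor out $\sum_iW_i'$. By Lemma \ref{lemma:mask}, the assumptions of Lemma \ref{lemma:two} now hold with $\lambda=\lceil L/2\rceil$, $\Omega=t^{2h}$, and $\E|\Pi|\le8^\ell\rho n_L$. This proves \eqref{eq:scale}.

Return to the original spaces. The coordinate $u$ is counted in $n_L$ only if $L\le2\ell\dim V_u$, and therefore $\sum_LLn_L\le4\ell\sum_u\dim V_u$. Hence
$$
\dim V_{[n]}\le\sum_L2L\kappa_L
\le8\ell\rho\,e^{c_2(\ell+(h\ln t)^{2/3})}\sum_u\dim V_u .
$$
Here $\rho\le t^{-2/(r-1)}e^{(\ln t)/h}$. Each of the quantities $(\ln t)/h$, $\ell$, and $(h\ln t)^{2/3}$ is $O(r(\ln t)^{4/5})$, and \eqref{eq:dim} follows. \hfill\qed

\subsection{Proof of Lemma \ref{lemma:two}}\label{sec:two}
The underlying identity is simple. If $w=a-b$ with $a\in V_A$ and $b\in V_B$, then
$$
a^{\otimes m}-b^{\otimes m}=\sum_{e=1}^m a^{\otimes(e-1)}\otimes w\otimes b^{\otimes(m-e)} .
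$$
Thus a space that contains the $m$th powers also contains tensors that involve $w$, and from these one can read off the $(m-1)$st powers modulo $w$. Only a small part of a space can involve a typical $W_i$. So if $\kappa$ is large, then the dimension needed to contain the powers drops sharply with each step in $m$, which cannot go on for long. To absorb the set $\Pi$, we run this argument for about $\E|\Pi|$ of the spaces $W_i$ at once.

\vspace*{.05in}
{\em 1) The probability space.} Let $j$ be the least positive even integer with $j\ge\E|\Pi|$, and let $D=\lfloor\kappa/j\rfloor$. Since $\kappa\le(2+\E|\Pi|)(D+1)$, it suffices to bound $D$, and we may assume that $D\ge1$.

Fix $j$ disjoint classes of $D$ indices in $[\kappa]$. Independently for each $g\in[j]$, choose a uniform index $J_g$ in the $g$th class and a pair $(A_g,B_g)$ for this index. Put $J=(J_1,\dots,J_j)$, and choose $\Pi$ independently. For $\sigma\in\{0,1\}^j$ let
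$$
X_\sigma=\Pi\cup\bigcup_{g:\,\sigma_g=1}A_g\cup\bigcup_{g:\,\sigma_g=0}B_g .
$$
Denote the law of $X_\sigma$ by $\nu_\sigma$, and put $\nu=2^{-j}\sum_\sigma\nu_\sigma$.

For each $g$, the set $X_\sigma$ is determined by $\Pi\cup A_g$ (or $\Pi\cup B_g$) and by the choices in the other classes. These choices are independent of $(J_g,A_g,B_g,\Pi)$. Hence $I(J_g;X_\sigma\mid J_1,\dots,J_{g-1})\le\ell$, and so $I(J;X_\sigma)\le j\ell$. In other words, the random variable
$$
\iota_\sigma=\ln\frac{\Pr(X_\sigma=x\mid J)}{\nu_\sigma(x)}\bigg|_{x=X_\sigma}
$$
has mean at most $j\ell$. Its negative part has mean at most $1$, because $\ln y\le y$. Call $\sigma$ {\em usable} if $\iota_\sigma\le16j\ell$. By Markov's inequality, each $\sigma$ is usable with probability at least $7/8$.

Let $\cG$ be the event that $|\Pi|\le4j$ and at least half of the $\sigma$ are usable. Each of the two conditions fails with probability at most $1/4$, so $\Pr(\cG)\ge1/2$. With $M=e^{16j\ell}$, any nonnegative functions $\delta_J$ satisfy
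\begin{equation}\label{eq:usable}
\E\Big(\sum_{\sigma\text{ usable}}\delta_J(X_\sigma)\,\Big|\,J\Big)\le2^jM\sum_x\nu(x)\delta_J(x).
\end{equation}

{\em 2) The spaces.} Let $Z=Z_1\oplus\dots\oplus Z_j$, where the $Z_g$ are new spaces of dimension $\lambda$. Fix a basis of $V$ that contains bases of all the $W_i$, and a basis of each $Z_g$. We regard $\cS=\Sym^j(V\oplus Z)$ as the space of homogeneous polynomials of degree $j$ in these basis vectors. A product of subspaces means the span of the products of their elements. Put $T=\lceil(\ln\Omega)^{1/3}\rceil$. We work in $\cS^{\otimes T}$, and use the word {\em monomial} also for a tensor product of $T$ monomials.

Choose linear maps $\alpha_g:W_{J_g}\to V_{A_g}$ and $\beta_g:W_{J_g}\to V_{B_g}$, depending only on $(J_g,A_g,B_g)$, such that
$$
\alpha_gw=\beta_gw+w\qquad(w\in W_{J_g}).
$$
Let $W_J=\sum_gW_{J_g}$. Denote by $\pi_J$ the substitution that sets the variables in $W_J$ to zero, and put $E_g=\pi_J\beta_g(W_{J_g})\subset V$. Define the following subspaces of $\cS$:
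\begin{gather*}
\cZ=\prod_gZ_g,\qquad P=\prod_g(Z_g+E_g),\\
Q=\prod_g(Z_g+E_g+W_J).
\end{gather*}
For a subspace $S\subset\cS$ and $0\le m\le T$ write
$$
S^{(m)}=S^{\otimes m}\otimes\cZ^{\otimes(T-m)} .
$$
For real $N>0$ define
\begin{equation}\label{eq:phi}
\phi_m(N)=\frac1{\lambda^{jT}}\min_{(U_J)}\E\Big(\frac{\dim U_J}N+\one_\cG\,[P^{(m)}:U_J]\Big),
\end{equation}
where the subspaces $U_J\subset\cS^{\otimes T}$ may depend on $J$ only.

The space $P^{(0)}$ has dimension $\lambda^{jT}$ and $\Pr(\cG)\ge1/2$. Also, for a given $J$ the space $P$ takes at most $\Omega^j$ values, each of dimension at most $(2\lambda)^j$, and we may let $U_J$ be the sum of all the corresponding $P^{(T)}$. These two observations give
\begin{equation}\label{eq:ends}
\phi_0(1)\ge1/2,\qquad\phi_T(N)\le\Omega^j2^{jT}/N .
\end{equation}
In the next three steps we prove that for $1\le m\le T$ and all $N,\Theta>0$
\begin{equation}\label{eq:rec}
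\phi_{m-1}(N/\Theta)\le\eta\,\Theta+32^{jT}\phi_m(N),
\end{equation}
where $\eta=D^{-j/2}M(240\ell)^{jT}$. Fix spaces $U_J$ that attain the minimum in \eqref{eq:phi}.

\vspace*{.05in}
{\em 3) Passing from $P$ to $Q$.} We have
$$
Q=\sum_{I\subset[j]}\Sym^{|I|}(W_J)\prod_{g\notin I}(Z_g+E_g).
$$
For $i=|I|$ the space $Z_I=\prod_{g\in I}Z_g$ has dimension $\lambda^i$, while
$$
\dim\Sym^i(W_J)\le(2j\lambda)^i/i!\le e^{2j}\lambda^i\le8^j\lambda^i .
$$
So $\Sym^i(W_J)$ is the sum of the images of $8^j$ linear maps $\psi$ defined on $Z_I$. Each $\psi$ gives a linear map $\cS\to\cS$ as follows. A monomial of degree exactly one in every $Z_g$, $g\in I$, is written as $zy$ with $z\in Z_I$ and is sent to $\psi(z)y$. All other monomials are sent to zero. The image of $P$ under this map is $\psi(Z_I)\prod_{g\notin I}(Z_g+E_g)$.

Thus $Q$ is the sum of the images of $P$ under $16^j$ linear maps that depend only on $J$. Applying them in the first $m$ tensor factors, we obtain $Q^{(m)}$ as the sum of the images of $P^{(m)}$ under at most $16^{jT}$ maps. Let $\tilde U_J$ be the sum of the images of $U_J$ under the same maps. Then
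\begin{equation}\label{eq:lift}
\begin{aligned}
\dim\tilde U_J&\le16^{jT}\dim U_J,\\
[Q^{(m)}:\tilde U_J]&\le16^{jT}[P^{(m)}:U_J].
\end{aligned}
\end{equation}

{\em 4) One space for all $J$.} For $x\subset[n]$ put $H_x=(\Sym^j(V_x+Z))^{(m)}$ if $|x|\le(\ell+4)j$, and $H_x=0$ otherwise. In the first case $\dim(V_x+Z)\le(4\ell+17)j\lambda$, so
$$
\dim\Sym^j(V_x+Z)\le\frac{((4\ell+18)j\lambda)^j}{j!}\le(60\ell\lambda)^j .
$$
Choose a subspace $U\subset\cS^{\otimes T}$ that minimizes
$$
\dim U+MN\sum_x\nu(x)[H_x:U],
$$
and put $\delta_J(x)=[H_x:U]-[H_x:U+\tilde U_J]\ge0$. Comparing $U$ with the zero space and with $U+\tilde U_J$, we get
\begin{gather}
\dim U\le MN(60\ell\lambda)^{jT},\label{eq:U}\\
M\sum_x\nu(x)\delta_J(x)\le\dim\tilde U_J/N .\label{eq:delta}
\end{gather}

Define
$$
Y_\sigma=\Big(\prod_{\sigma_g=1}(Z_g+\alpha_gW_{J_g})\prod_{\sigma_g=0}(Z_g+\beta_gW_{J_g})\Big)^{(m)},
$$
and let $Y$ be the sum of the $Y_\sigma$ over the usable $\sigma$. On the event $\cG$ we have $Y_\sigma\subset Q^{(m)}\cap H_{X_\sigma}$. For any subspace $S$, the difference $[S:U]-[S:U+\tilde U_J]$ equals $[S\cap(U+\tilde U_J):U]$, which is increasing in $S$. Hence on $\cG$
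$$
[Y_\sigma:U]\le[Q^{(m)}:\tilde U_J]+\delta_J(X_\sigma).
$$
Summing over the usable $\sigma$ and using \eqref{eq:usable}, \eqref{eq:delta}, and \eqref{eq:lift}, we obtain
\begin{equation}\label{eq:Y}
\E\big(\one_\cG[Y:U]\big)\le2^j16^{jT}\lambda^{jT}\phi_m(N).
\end{equation}

{\em 5) Lowering $m$.} Let $\cM_J\subset\cS^{\otimes T}$ be the span of the monomials that contain variables from at least $j/2$ of the spaces $W_{J_1},\dots,W_{J_j}$. Suppose that a monomial contains variables from $n_g$ of the spaces $W_i$ of the $g$th class. Then $\sum_gn_g\le jT$, and the monomial belongs to $\cM_J$ with probability at most
$$
\sum_{|I|=j/2}\ \prod_{g\in I}\frac{n_g}D\le D^{-j/2}\prod_g(1+n_g)\le D^{-j/2}2^{jT}.
$$
Order the monomials in any way. The nonzero elements of $U$ have exactly $\dim U$ distinct leading monomials. The leading monomials of $U\cap\cM_J$ are among them and lie in $\cM_J$. Therefore
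\begin{equation}\label{eq:few}
\E\dim(U\cap\cM_J)\le D^{-j/2}2^{jT}\dim U .
\end{equation}

For $I\subset[j]$ define a linear map $\theta_{J,I}:\cS\to\cS$ in two stages. First discard all monomials except those of degree exactly one in every $Z_g$, $g\notin I$. Then, for every $g$, replace the $\lambda$ variables of $W_{J_g}$ by the $\lambda$ variables of $Z_g$. Put
\begin{gather*}
\Phi_{J,I}=\pi_J^{\otimes(m-1)}\otimes\theta_{J,I}\otimes\mathrm{id}^{\otimes(T-m)},\\
U_J'=\sum_{I\subset[j]}\Phi_{J,I}(U\cap\cM_J).
\end{gather*}
We claim that for every outcome in $\cG$ there is a set $I$ such that
\begin{equation}\label{eq:onto}
P^{(m-1)}\subset\Phi_{J,I}(Y\cap\cM_J).
\end{equation}

There are at least $2^{j-1}$ usable vectors $\sigma$ and, since $j$ is even, fewer than $2^{j-1}$ subsets of $[j]$ of size less than $j/2$. Hence there are scalars $\gamma_\sigma$, not all zero and supported on the usable $\sigma$, such that
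$$
\hat\gamma(I):=\sum_\sigma\gamma_\sigma\prod_{g\in I}\sigma_g=0\qquad\text{whenever }|I|<j/2
$$
(a null design in the sense of \cite{FP}). The map $\gamma\mapsto\hat\gamma$ is unitriangular, so $\hat\gamma\ne0$. Let $I$ be a set with $\hat\gamma(I)\ne0$ that is minimal under inclusion.

Take any vectors $w_{g,e}\in W_{J_g}$ and $z_{g,e}\in Z_g$ for $g\in[j]$, $e\in[m]$, and any $\zeta\in\cZ^{\otimes(T-m)}$. Write $y_{g,e}=z_{g,e}+\beta_gw_{g,e}$ and put
$$
f_\sigma=\bigotimes_{e=1}^m\Big(\prod_g(y_{g,e}+\sigma_gw_{g,e})\Big)\otimes\zeta,\qquad
f=\sum_\sigma\gamma_\sigma f_\sigma .
$$
Then $f_\sigma\in Y_\sigma$, and so $f\in Y$. Expand $f_\sigma$ as a multilinear polynomial in $\sigma$, using $\sigma_g^2=\sigma_g$. In the coefficient of $\prod_{g\in I'}\sigma_g$, every monomial contains a variable from each $W_{J_g}$, $g\in I'$. In $f$ this coefficient is multiplied by $\hat\gamma(I')$, which shows that $f\in\cM_J$.

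After $\pi_J$ is applied, the first $m-1$ tensor factors of $f_\sigma$ do not depend on $\sigma$. The sum over $\sigma$ can then be taken inside the $m$th factor, where it gives
$$
\sum_{I'\subset[j]}\hat\gamma(I')\prod_{g\in I'}w_{g,m}\prod_{g\notin I'}y_{g,m}.
$$
The first stage of $\theta_{J,I}$ removes the terms with $I'\not\subset I$, and the terms with $I'\subsetneq I$ vanish by the choice of $I$. What remains after this stage is $\hat\gamma(I)\prod_{g\in I}w_{g,m}\prod_{g\notin I}z_{g,m}$. Thus, if $\bar w\in Z_g$ denotes the copy of $w\in W_{J_g}$, then $\Phi_{J,I}f$ equals
$$
\hat\gamma(I)\bigotimes_{e=1}^{m-1}\Big(\prod_g\pi_Jy_{g,e}\Big)\otimes\Big(\prod_{g\in I}\bar w_{g,m}\prod_{g\notin I}z_{g,m}\Big)\otimes\zeta .
$$
The vector $\pi_Jy_{g,e}$ ranges over all of $Z_g+E_g$. So these tensors span $P^{(m-1)}$, and \eqref{eq:onto} is proved.

It follows that on $\cG$
$$
[P^{(m-1)}:U_J']\le[Y\cap\cM_J:U\cap\cM_J]\le[Y:U].
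$$
Also, by \eqref{eq:few} and \eqref{eq:U},
$$
\E\dim U_J'\le2^jD^{-j/2}2^{jT}MN(60\ell\lambda)^{jT}\le\eta N\lambda^{jT}.
$$
The spaces $U_J'$ depend only on $J$. Substituting them in the definition of $\phi_{m-1}(N/\Theta)$ and using \eqref{eq:Y}, we obtain \eqref{eq:rec}.

\vspace*{.05in}
{\em 6) Conclusion.} Apply \eqref{eq:rec} with $N=\Theta^m$ for $m=1,\dots,T$. By \eqref{eq:ends},
$$
\frac12\le32^{jT^2}\Big(\eta\,\Theta+\frac{\Omega^j2^{jT}}{\Theta^T}\Big).
$$
For $\Theta=4\cdot64^{jT}\Omega^{j/T}$ the second term contributes at most $1/4$ to the right-hand side. Hence
$$
D^{j/2}\le16\cdot32^{jT^2}\,64^{jT}\,\Omega^{j/T}e^{16j\ell}(240\ell)^{jT}.
$$
Take logarithms and divide by $j$. Since $T\ln\ell\le T^2+\ell$, we get
$$
\ln D\le c_3\Big(T^2+\ell+\frac{\ln\Omega}T\Big)\le c_4\big(\ell+(\ln\Omega)^{2/3}\big),
$$
as required. \hfill\qed

\section{An Upper Bound on the Rate of Group LRC Codes: Proof of \eqref{eq:rate}}
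We use the following standard facts about finite groups (see, e.g., \cite{Rob}). A minimal normal subgroup is either an elementary abelian $p$-group or a direct product of nonabelian simple groups. A normal subgroup of a direct product of nonabelian simple groups is the product of some of the factors. A subdirect product of nonabelian simple groups is isomorphic to a direct product of such groups.

Let $\cC$ be a subgroup of a product of finite groups $\Gamma_1\times\dots\times\Gamma_n$ that projects onto every factor and has $t$ disjoint recovering sets of size at most $r$ for every coordinate. We prove by induction on $\sum_u|\Gamma_u|$ that
\begin{equation}\label{eq:group}
\ln|\cC|\le\varepsilon(r,t)\sum_u\ln|\Gamma_u| .
\end{equation}
This implies \eqref{eq:rate}, on taking for $\Gamma_u\subset\Gamma$ the projection of the code on the coordinate $u$. Note that $R$ is a recovering set of $v$ exactly when every codeword that is trivial on $R$ is trivial at $v$. In this case recovery is a surjective homomorphism $\cC_R\to\Gamma_v$.

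If all the $\Gamma_u$ are trivial, there is nothing to prove. Otherwise we define normal subgroups $N_u\subset\Gamma_u$, not all trivial, and check two properties:
\begin{itemize}
\item[(a)] for every recovering set $R$ of every $v$, recovery maps the group $M_R=\cC_R\cap\prod_{u\in R}N_u$ into $N_v$;
\item[(b)] the subcode $\cC'=\cC\cap\prod_uN_u$ satisfies $\ln|\cC'|\le\varepsilon(r,t)\sum_u\ln|N_u|$.
\end{itemize}
By (a), the code $\cC/\cC'\subset\prod_u\Gamma_u/N_u$ keeps the recovering sets of $\cC$. The induction hypothesis for this code, added to (b), gives \eqref{eq:group}.

\vspace*{.05in}
{\em Case 1: for some prime $p$, one of the $\Gamma_u$ has a minimal normal $p$-subgroup.} For each $u$ let $N_u$ be the product of all minimal normal $p$-subgroups of $\Gamma_u$. It is a vector space over $\ff_p$ on which $\Gamma_u$ acts completely reducibly by conjugation. Since $\cC_R$ projects onto each $\Gamma_u$, $u\in R$, it acts completely reducibly on $\prod_{u\in R}N_u$, and hence on the submodule $M_R$. So $M_R$ is a product of minimal normal $p$-subgroups of $\cC_R$. A surjective homomorphism sends each of them to a minimal normal $p$-subgroup or to the identity, which proves (a).

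The subcode $\cC'$ is a vector space over $\ff_p$. Let $V_u$ be the space of linear functionals on $\cC'$ that depend only on the coordinate $u$. These spaces span the dual of $\cC'$, and $\dim V_u\le\log_p|N_u|$. If $R$ is a recovering set of $v$, then every vector annihilated by $V_R$ is annihilated by $V_v$, that is, $V_v\subset V_R$. Thus (b) follows from \eqref{eq:dim}.

\vspace*{.05in}
{\em Case 2: all minimal normal subgroups of all the $\Gamma_u$ are nonabelian.} Let $N_u$ be the product of all minimal normal subgroups of $\Gamma_u$. It is a direct product of nonabelian simple groups. The projection of $M_R$ on a coordinate $u\in R$ is normal in $\Gamma_u$, so it is a product of simple factors of $N_u$. Therefore $M_R$ is a subdirect product, and hence a direct product, of nonabelian simple groups. Its image in $\Gamma_v$ is a normal subgroup of the same form. The group $\Gamma_v$ permutes the simple factors of this image, and the product over each orbit is a minimal normal subgroup. This proves (a).

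For the same reason $\cC'$ is a direct product of nonabelian simple groups $S_1,S_2,\dots$. The order of its projection on the coordinate $u$ is the product of $|S_i|$ over those $S_i$ that project nontrivially, and it is at most $|N_u|$. A codeword that is nontrivial at $v$ is also nontrivial on each of the $t$ recovering sets of $v$. So every $S_i$ projects nontrivially on at least $t+1$ coordinates, and
$$
(t+1)\ln|\cC'|\le\sum_u\ln|N_u| .
$$
Since $\varepsilon(r,t)\ge1/t$, this gives (b) and completes the proof of Theorem \ref{thm:main}. \hfill\qed

\begin{thebibliography}{99}
\bibitem{TB} I. Tamo and A. Barg, ``Bounds on locally recoverable codes with multiple recovering sets,'' in {\em Proc. IEEE ISIT}, 2014.
\bibitem{TBF} I. Tamo, A. Barg, and A. Frolov, ``Bounds on the parameters of locally recoverable codes,'' {\em IEEE Trans. Inf. Theory}, vol.~62, 2016.
\bibitem{WZL} A. Wang, Z. Zhang, and M. Liu, ``Achieving arbitrary locality and availability in binary codes,'' in {\em Proc. IEEE ISIT}, 2015.
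\bibitem{PLK} N. Prakash, V. Lalitha, and P. V. Kumar, ``Codes with locality for two erasures,'' in {\em Proc. IEEE ISIT}, 2014.
\bibitem{BK} S. B. Balaji and P. V. Kumar, ``Bounds on the rate and minimum distance of codes with availability,'' arXiv:1611.00159.
\bibitem{KC} S. Kadhe and R. Calderbank, ``Rate optimal binary linear locally repairable codes with small availability,'' arXiv:1701.02456.
\bibitem{BGT} A. Bhattacharyya, S. Gopi, and A. Tal, ``Lower bounds for 2-query LCCs over large alphabet,'' in {\em Proc. RANDOM}, 2017.
\bibitem{KT} J. Katz and L. Trevisan, ``On the efficiency of local decoding procedures for error-correcting codes,'' in {\em Proc. ACM STOC}, 2000.
\bibitem{IS} E. Iceland and A. Samorodnitsky, ``On coset leader graphs of structured linear codes,'' {\em Discrete Comput. Geom.}, vol.~63, 2020.
\bibitem{DGGW} Z. Dvir, S. Gopi, Y. Gu, and A. Wigderson, ``Spanoids -- an abstraction of spanning structures, and a barrier for LCCs,'' arXiv:1809.10372.
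\bibitem{KdW} I. Kerenidis and R. de Wolf, ``Exponential lower bound for 2-query locally decodable codes via a quantum argument,'' {\em J. Comput. Syst. Sci.}, vol.~69, 2004.
\bibitem{KM1} P. K. Kothari and P. Manohar, ``An exponential lower bound for linear 3-query locally correctable codes,'' in {\em Proc. ACM STOC}, 2024.
\bibitem{KM2} P. K. Kothari and P. Manohar, ``Exponential lower bounds for smooth 3-LCCs and sharp bounds for designs,'' in {\em Proc. IEEE FOCS}, 2024.
\bibitem{AG} O. Alrabiah and V. Guruswami, ``Near-tight bounds for 3-query locally correctable binary linear codes via rainbow cycles,'' in {\em Proc. IEEE FOCS}, 2024.
\bibitem{Lin} A. D. Lin, ``A short proof and generalization of the rainbow cycle theorem and improved bounds for binary even-query LCCs,'' arXiv:2611.05034.
\bibitem{MNSZ} E. Mossel, J. Niles-Weed, N. Sun, and I. Zadik, ``A second moment proof of the spread lemma,'' preprint, 2022.
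\bibitem{DS} Z. Dvir and A. Shpilka, ``Locally decodable codes with two queries and polynomial identity testing for depth 3 circuits,'' {\em SIAM J. Comput.}, vol.~36, 2007.
\bibitem{RV} S. Rao and A. Vardy, ``Lower bound on the redundancy of PIR codes,'' preprint, 2016.
\bibitem{FP} P. Frankl and J. Pach, ``On the number of sets in a null $t$-design,'' {\em European J. Combin.}, vol.~4, 1983.
\bibitem{Rob} D. J. S. Robinson, {\em A Course in the Theory of Groups}, 2nd ed., Springer, 1996.
\end{thebibliography}

\end{document}
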